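\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\G{\Gamma}
\def\g{\gamma}
\def\eps{\varepsilon}
\def\bs{\backslash}
\def\Ecal{{\mathcal E}}
\def\Pcal{{\mathcal P}}
\newcommand\Diff{\operatorname{Diff}}
\newcommand\Homeo{\operatorname{Homeo}}
\newcommand\Mod{\operatorname{Mod}}
\newcommand\MW{\operatorname{MW}}
\newcommand\Orth{\operatorname{O}}
\newcommand\SO{\operatorname{SO}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

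\title[Virtual Nielsen realization]{The virtual Nielsen realization problem for rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M_n$ be the complex projective plane blown up at $n$ points. Its topological mapping class group is the hyperbolic lattice $\Orth(1,n;\ZZ)$. We prove that a finite index subgroup of this group is realized by a group of diffeomorphisms of $M_n$ whenever $n\le 9$. By a theorem of Friedman and Morgan this range is the largest possible. The subgroup can be taken to be a congruence subgroup of level $4$, and the diffeomorphisms to preserve a volume form.

This is the opposite of what happens for surfaces of large genus and for the K3 surface. The proof combines twists along exceptional curves with, when $n=9$, the fiberwise translations of an elliptic fibration.
\end{abstract}
\maketitle

\section{Introduction}
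The \emph{mapping class group} of a closed, oriented manifold $M$ is the group $\Mod(M):=\pi_0(\Homeo^+(M))$. When $M$ is smooth, a subgroup $\Lambda\subset\Mod(M)$ is \emph{realized by diffeomorphisms} if its inclusion lifts to a homomorphism $\Lambda\to\Diff^+(M)$. The Nielsen realization problem asks which subgroups have this property; see \cite{MT} for a survey. The whole group often fails to have it because of its finite subgroups. The \emph{virtual} realization problem sets torsion aside, and asks whether some subgroup of finite index is realized.

In the best known cases the answer is no. Morita \cite{Mo} found obstructions for surfaces of large genus, and Giansiracusa \cite{Gi} and Giansiracusa--Kupers--Tshishiku \cite{GKT} found obstructions for the K3 surface. These are rational cohomology classes, and so they survive in every subgroup of finite index.

In this paper we solve the virtual realization problem for the $4$-manifolds that underlie rational surfaces. Apart from $S^2\times S^2$, whose mapping class group is finite, these are the manifolds
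\[
M_n:=\CC\PP^2\,\#\,n\,\overline{\CC\PP}{}^2 .
\]
Our results are as follows.
\begin{enumerate}
\item For $n\le 9$ we realize an explicit finite index subgroup of $\Mod(M_n)$ by diffeomorphisms. See Theorem \ref{thm:main} and Corollary \ref{cor:iff}.
\item We show that a smaller subgroup of finite index can be made to act trivially on a ball. See Theorem \ref{thm:ball}.
\item We apply this to flat bundles, to the cohomology of diffeomorphism groups and to connected sums. See Corollaries \ref{cor:flat} and \ref{cor:sum}.
\end{enumerate}

\subsection{The realization theorem}
Let $H:=H_2(M_n;\ZZ)$ with its intersection form. It has the usual orthogonal basis $h,e_1,\dots,e_n$, with $h\cdot h=1$ and $e_i\cdot e_i=-1$. By the work of Freedman, Perron and Quinn \cite{F,P,Q}, the action on $H$ identifies $\Mod(M_n)$ with $\Orth(H)=\Orth(1,n;\ZZ)$.

Let $\Orth^+(H)$ be the index $2$ subgroup that preserves the cone
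\[
\Pcal:=\{x\in H\otimes\RR : x\cdot x>0,\ x\cdot h>0\},
\]
and let $\G(m)\subset\Orth^+(H)$ consist of the elements that act trivially on $H/mH$. Write $K:=-3h+e_1+\dots+e_n$ for the canonical class, and put
\[
\Lambda_n:=\{\g\in\G(2) : \g K\equiv K \bmod 4H\}.
\]
Then $\G(4)\subset\Lambda_n\subset\G(2)$, so that $\Lambda_n$ has finite index in $\Mod(M_n)$.

\begin{theorem}[{\bf Realization at level $4$}]\label{thm:main}
Let $n\le 9$. There is a homomorphism
\[
s:\Lambda_n\to\Diff^+(M_n)
\]
such that $s(\g)_*=\g$ for all $\g\in\Lambda_n$. Its image preserves a smooth volume form.
\end{theorem}

Wall \cite{W} proved that for $n\le 9$ each single element of $\Orth(H)$ is induced by a diffeomorphism. The point of Theorem \ref{thm:main} is that on $\Lambda_n$ these diffeomorphisms can be chosen so that all relations hold exactly. For $n\ge 10$, Friedman and Morgan \cite{FM} proved that the image of $\Diff^+(M_n)$ in $\Orth(H)$ has infinite index. We therefore have a complete answer.

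\begin{corollary}[{\bf The virtual realization problem}]\label{cor:iff}
A finite index subgroup of $\Mod(M_n)$ is realized by diffeomorphisms of $M_n$ if and only if $n\le 9$.
\end{corollary}

\begin{remark}
The group $\Mod(M_n)$ is finite for $n\le 1$ and virtually free for $n=2$, so in these cases Corollary \ref{cor:iff} follows from Wall's theorem. For $n\geq 2$ it has virtual cohomological dimension $n-1$. To our knowledge none of the cases $3\le n\le 9$ was known, even with homeomorphisms in place of diffeomorphisms.
\end{remark}

Earlier work on $M_n$ mostly concerns finite subgroups. Lee \cite{L} showed that all of $\Mod(M_n)$ is realized for $n\le 1$, but that some finite subgroups of $\Mod(M_2)$ are not. Baraglia \cite{B} found finite groups of mapping classes that are not realized for larger connected sums of projective planes. So it is necessary to pass to a subgroup. An elementary argument in the same spirit shows that level $2$ is not enough.

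\begin{proposition}[{\bf No realization at level $2$}]\label{prop:level2}
If $n\ge 4$ then $\G(2)$ is not realized by diffeomorphisms of $M_n$.
\end{proposition}

We also prove a relative version of Theorem \ref{thm:main}.

\begin{theorem}[{\bf Realization relative to a ball}]\label{thm:ball}
Let $n\le 9$. There is a ball $B\subset M_n$ and a finite index subgroup of $\Mod(M_n)$ that is realized by diffeomorphisms fixing $B$ pointwise.
\end{theorem}

\subsection{Two applications}
The group $\G(4)$ is torsion-free. For $n\ge 2$ the quotient $\G(4)\bs\HH^n$ of the hyperbolic space $\HH^n=\Pcal/\RR_{>0}$ is therefore a hyperbolic manifold of finite volume.

\begin{corollary}[{\bf Flat bundles}]\label{cor:flat}
Let $2\le n\le 9$.
\begin{enumerate}
\item There is a flat, smooth $M_n$-bundle over $\G(4)\bs\HH^n$ whose monodromy on $H$ is the inclusion $\G(4)\subset\Orth(H)$.
\item For every $\QQ[\Mod(M_n)]$-module $V$, the natural map
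\[
H^*(\Mod(M_n);V)\to H^*(B\Diff^+(M_n);V)
\]
is injective. It remains so if $\Diff^+(M_n)$ is given the discrete topology.
\end{enumerate}
\end{corollary}

\begin{corollary}[{\bf Connected sums}]\label{cor:sum}
Let $N$ be any connected, oriented, smooth $4$-manifold and let $n\le 9$. Then a finite index subgroup of $\Orth(1,n;\ZZ)$ acts smoothly on $N\# M_n$, inducing the trivial action on $H_2(N)$ and the standard one on $H_2(M_n)$.
\end{corollary}

\subsection{The method and its sources}
Each exceptional curve $E$ on a complex surface gives a diffeomorphism $\tau_E$, supported near $E$, that acts on homology as the reflection in $E$. It is not an involution. However, twists along disjoint curves commute, and so they define an action of a right-angled \emph{Artin} group. The reflections generate the corresponding right-angled \emph{Coxeter} group. We lift a word in the reflections by replacing each letter by $\tau_E$ or by $\tau_E^{-1}$, according to a sign that is read off from $K$ modulo $4$.

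For $n\le 8$ this Coxeter group has finite index in $\Mod(M_n)$. For $n=9$ it does not. What is missing is a free abelian group of rank $8$ that fixes the isotropic vector $K$. We supply it by the translations of the elliptic fibration with fiber class $-K$, and choose the twists compatibly with these translations.

Each ingredient has a history. That a right-angled Coxeter group virtually embeds in the corresponding Artin group, by way of a coorientation of its walls, is a familiar device in geometric group theory; see Crisp--Wiest \cite{CW} and Haglund--Wise \cite{HW}, and compare Davis--Januszkiewicz \cite{DJ}. Kapovich \cite{K} used diffeomorphisms with disjoint supports to make right-angled Artin groups act on manifolds. The chambers that occur for $n\le 8$ are the right-angled polyhedra of Potyagailo--Vinberg \cite{PV}, whose relation with $\G(2)$ was studied by Everitt--Ratcliffe--Tschantz \cite{ERT}; their relation with exceptional curves goes back to \cite{FM}. Fiberwise translations, including non-holomorphic ones, were used by Farb and Looijenga \cite{FL1,FL2} to realize the unipotent radical of the stabilizer of an isotropic vector.

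\subsection{More than nine points}
For $n\ge 10$ one can replace $\Mod(M_n)$ by the subgroup of classes that contain a diffeomorphism. Our construction does not extend to that setting, and we leave the following open.

\begin{question}
Let $n\ge 10$. Is a finite index subgroup of the image of $\Diff^+(M_n)$ in $\Orth(H)$ realized by diffeomorphisms?
\end{question}

\section{Preliminary material}\label{sect:prelim}
The purpose of this section is to describe $\G(2)$ in terms of the curves and automorphisms of a complex surface. The facts are classical, but we need them in a precise form and so we include proofs.

For $n\le 1$ the group $\Orth(H)$ is finite and $\Lambda_n$ is trivial, so there is nothing to prove. \emph{In Sections \ref{sect:prelim}--\ref{sect:ball} we assume that $2\le n\le 9$.}

\subsection{The complex surface}\label{subsect:surface}
We give $M_n$ the structure of a blow-up $X$ of $\PP^2$, identify $H$ with its Picard group, and single out a group $G$ of automorphisms of $X$. Table \ref{table} lists our choices.

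\begin{table}[h]
\centering
\caption{The surface $X$ and the group $G$.}\label{table}
\begin{tabular}{@{}lll@{}}
\toprule
$n$ & $X$ & $G$\\
\midrule
$2,\dots,7$ & del Pezzo surface of degree $9-n$ & trivial\\
$8$ & del Pezzo surface of degree $1$ & $\langle\beta\rangle$\\
$9$ & rational elliptic surface & $\MW\rtimes\langle\iota\rangle$\\
\bottomrule
\end{tabular}
\end{table}

For $n\le 8$ the class $-K$ is ample. For $n=8$ we let $\beta$ be the Bertini involution, which fixes $K$ and acts as $-1$ on $K^\perp$; see \cite[Chapter 8]{D}.

For $n=9$ we blow up the base points of a general pencil of plane cubics. This gives an elliptic fibration $\pi:X\to\PP^1$ with reduced, irreducible fibers of class $F=-K$. Choose a section $O$ as the zero section. We use the following standard facts; see \cite{SS}. The Mordell--Weil group $\MW$ of sections acts on $X$ by fiberwise translations, and this action is simply transitive on the set of sections. Fiberwise inversion is an involution $\iota$ of $X$ that fixes $O$ pointwise. Since the fibers are irreducible, restriction to the generic fiber identifies $F^\perp/\ZZ F$ with the group of degree $0$ divisor classes on that fiber. So $\MW\cong F^\perp/\ZZ F\cong\ZZ^8$, and on $F^\perp/\ZZ F$ the translations act trivially while $\iota$ acts as $-1$.

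Let $\Ecal$ be the set of \emph{exceptional curves} on $X$, that is, of smooth rational curves of self-intersection $-1$. Such a curve is determined by its class, and we use the same letter for both. Note that $K\cdot E=-1$ for $E\in\Ecal$. Distinct $E,E'\in\Ecal$ satisfy $E\cdot E'\ge 0$, with equality exactly when they are disjoint.

Every irreducible curve $D\subset X$ with $D\cdot D<0$ belongs to $\Ecal$. Indeed, $K\cdot D<0$, because either $-K$ is ample or $D$ is not contained in a fiber, and the adjunction formula does the rest. In particular $\Ecal$ contains $e_1,\dots,e_n$ and $h-e_1-e_2$, and so it spans $H$. For $n=9$ it is the set of sections of $\pi$.

\begin{lemma}[{\bf The action of $G$ on $\Ecal$}]\label{lemma:G}
The following hold.
\begin{enumerate}
\item $G$ acts faithfully on $H$.
\item The stabilizer $G_E$ of $E\in\Ecal$ has order at most $2$ and fixes $E$ pointwise.
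\item $G$ has finitely many orbits on $\Ecal$, and on the set of pairs of disjoint members of $\Ecal$.
\item $G$ preserves a smooth volume form $\mu$ on $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n\le 8$. Then $K^\perp$ is negative definite, and so $\Ecal$ is finite. For $n=8$ we have $\beta E=-2K-E\ne E$ for all $E\in\Ecal$. Items (1)--(3) follow, and (4) is obtained by averaging.

Let $n=9$. Then $G$ is transitive on $\Ecal$ and $G_O=\langle\iota\rangle$. As $\iota$ acts nontrivially on $H$, this gives (1) and (2). The classes $O$ and $F$ span a unimodular sublattice of signature $(1,1)$. Its orthogonal complement $L$ is negative definite. A section $E$ disjoint from $O$ has $E\cdot O=0$, $E\cdot F=1$ and $E\cdot E=-1$. These equations fix the component of $E$ in $\ZZ O+\ZZ F$ and the length of its component in $L$. So there are finitely many such $E$, which gives (3).

For (4), the canonical bundle of $X$ is the pullback by $\pi$ of a line bundle on $\PP^1$. Choose a Hermitian metric on the latter. A local frame gives a nowhere vanishing holomorphic $2$-form $\Omega$ on the preimage of an open subset of $\PP^1$. Translations preserve the holomorphic $1$-forms of a smooth fiber and $\iota$ negates them, so $g^*\Omega=\pm\Omega$ for $g\in G$. Hence the globally defined form $\mu:=\Omega\wedge\overline\Omega/|\Omega|^2$ is $G$-invariant.
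\end{proof}

From now on we also regard $G$ as a subgroup of $\Orth^+(H)$.

\subsection{The reflection group}
Let $R$ be the set of $v\in H$ with $v\cdot v=-1$. Since $K$ is characteristic, $K\cdot v$ is odd for $v\in R$. Each $v\in R$ defines a reflection
\[
r_v(x):=x+2(x\cdot v)v ,
\]
which lies in $\G(2)$. Let $W$ be the normal subgroup of $\Orth^+(H)$ that these reflections generate. The \emph{mirrors} $v^\perp\cap\Pcal$ form a locally finite family in $\Pcal$, and the components of the complement of their union are the \emph{chambers}. We use the basic theorem on discrete reflection groups of hyperbolic space \cite{V}: the group $W$ permutes the chambers simply transitively, and together with the reflections in the walls of any one chamber it forms a Coxeter system.

\begin{proposition}[{\bf $W$ is right-angled}]\label{prop:coxeter}
The set
\[
C:=\{x\in\Pcal : x\cdot E>0\text{ for all }E\in\Ecal\}
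\]
is a chamber. Its stabilizer in $\Orth^+(H)$ permutes $\Ecal$ and fixes $K$. The group $W$ is generated by the $r_E$ with $E\in\Ecal$, with defining relations
\begin{equation}\label{eq:relations}
r_E^2=1,\qquad r_Er_{E'}=r_{E'}r_E\quad\text{if }E\cdot E'=0.
\end{equation}
\end{proposition}
\begin{proof}
The set $C$ is convex, and it is nonempty because it contains the ample classes. An irreducible curve either lies in $\Ecal$ or has its class in the closure of $\Pcal$. So each $x\in C$ is positive on every nonzero effective divisor.

Let $v\in R$. Replacing $v$ by $-v$ if necessary, we may assume that $K\cdot v\le -1$. Then $(K-v)\cdot(-K)=-K\cdot K+K\cdot v<0$. As $-K$ is nef, $K-v$ is not effective. Riemann--Roch now gives
\[
h^0(v)\ge 1+\tfrac12(v\cdot v-K\cdot v)\ge 1 .
\]
So $v$ is effective, and its mirror misses $C$. Thus $C$ is a nonempty intersection of half-spaces bounded by mirrors, and it meets no mirror. It is therefore a chamber.

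The walls of $C$ are among the mirrors of the $E\in\Ecal$. Each of these is indeed a wall: if $x\in C$, then $x+(x\cdot E)E$ lies in $\Pcal\cap E^\perp$ and is positive on every other member of $\Ecal$. So the stabilizer of $C$ permutes $\Ecal$. It fixes $K$, because $\Ecal$ spans $H$ and $K\cdot E=-1$ for all $E\in\Ecal$.

Finally, let $E\ne E'$. If $E\cdot E'=0$ then $r_Er_{E'}$ has order $2$. Otherwise $E\cdot E'\ge 1$, so the span of $E$ and $E'$ is not negative definite. The two mirrors then do not meet in $\Pcal$, and $r_Er_{E'}$ has infinite order. This gives \eqref{eq:relations}.
\end{proof}

Since $G$ preserves $C$, the subgroup generated by $W$ and $G$ is a semidirect product $W\rtimes G$.

\subsection{The congruence subgroup of level two}

\begin{proposition}\label{prop:gamma2}
The group $\G(2)$ is contained in $W\rtimes G$.
\end{proposition}
\begin{proof}
We begin with a general observation. Let $g$ be an isometry of finite order of a unimodular lattice $L$, with $g\equiv 1 \bmod 2$. Then $g^2\equiv 1\bmod 4$, so $g^2=1$ by Minkowski's lemma. The projections $(1\pm g)/2$ preserve $L$. Hence $L$ is the orthogonal sum of the eigenlattices $L_+$ and $L_-$, and both are unimodular. If $L_-$ is even and definite, it follows that its rank is divisible by $8$.

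Now write $\g\in\G(2)$ as $wg$, where $w\in W$ and $gC=C$. Then $g\in\G(2)$, and $g$ permutes $\Ecal$ and fixes $K$. We must show that $g\in G$.

Suppose that $n\le 8$. Then $K^\perp$ is even and negative definite of rank $n$, so $g$ has finite order. Its $(-1)$-eigenlattice lies in $K^\perp$. By the observation, applied to $H$, either $g=1$, or $n=8$ and $g=\beta$.

Suppose that $n=9$. Choose $t\in\MW$ with $tO=gO$. Then $t^{-1}g$ fixes $O$ and $F$, and so preserves their orthogonal complement $L$. This is an even, unimodular, negative definite lattice of rank $8$, which maps isomorphically onto $F^\perp/\ZZ F$. As $t$ acts trivially on that quotient, $t^{-1}g$ acts trivially on $L/2L$. By the observation it acts on $L$ as $\pm1$. So $t^{-1}g$ is $1$ or $\iota$.
\end{proof}

\section{Lifting the reflections: proof of Theorem \ref{thm:main}}\label{sect:main}
We first give an algebraic criterion for the existence of a lift, and then construct diffeomorphisms that satisfy it.

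\subsection{The sign rule}

\begin{proposition}[{\bf Lifting criterion}]\label{prop:lift}
Let $G'\subset G$ be a subgroup, and let $g\mapsto\hat g$ be a homomorphism $G'\to\Diff^+(M_n)$ with $\hat g_*=g$. Suppose we are given $\tau_E\in\Diff^+(M_n)$ for each $E\in\Ecal$, such that
\begin{enumerate}
\item[(a)] $(\tau_E)_*=r_E$;
\item[(b)] $\tau_E\tau_{E'}=\tau_{E'}\tau_E$ whenever $E\cdot E'=0$;
\item[(c)] $\hat g\,\tau_E\,\hat g^{-1}=\tau_{gE}$ for all $g\in G'$.
\end{enumerate}
Then the group
\[
\Lambda(G'):=\{\g\in W\rtimes G' : \g K\equiv K\bmod 4H\}
\]
admits a homomorphism $s$ to the group generated by the $\tau_E$ and the $\hat g$, with $s(\g)_*=\g$.
\end{proposition}
\begin{proof}
For $v\in R$ the integer $K\cdot v$ is odd, so we can define $\eps(v)\in\{\pm1\}$ by
\[
\eps(v)\equiv -K\cdot v \pmod 4 .
\]
This function has the two properties
\begin{equation}\label{eq:eps}
\eps(-v)=-\eps(v),\qquad \eps(\g v)=\eps(v)\quad\text{for }\g\in\Lambda(G').
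\end{equation}
Given a word $w=r_{E_1}\cdots r_{E_k}$, put $w_j:=r_{E_1}\cdots r_{E_j}$ and $w_0:=1$, and define
\begin{equation}\label{eq:sigma}
\sigma(w):=\tau_{E_1}^{\eps_1}\cdots\tau_{E_k}^{\eps_k},\qquad\text{where }\eps_j:=\eps(w_{j-1}E_j).
\end{equation}

We claim that $\sigma(w)$ depends only on the element $w\in W$. By Proposition \ref{prop:coxeter}, two words for the same element differ by a sequence of moves of two kinds. One inserts or deletes a pair $r_Er_E$. The other exchanges adjacent letters $r_E,r_{E'}$ with $E\cdot E'=0$. Neither move changes the exponents of the remaining letters. Let $u\in W$ be the product of the letters that precede the pair. The pair $r_Er_E$ contributes
\[
\tau_E^{\eps(uE)}\,\tau_E^{\eps(ur_EE)}=\tau_E^{\eps(uE)}\,\tau_E^{\eps(-uE)}=1 .
\]
In the second move $r_EE'=E'$ and $r_{E'}E=E$. So in either order the pair contributes the two factors $\tau_E^{\eps(uE)}$ and $\tau_{E'}^{\eps(uE')}$, and these commute by (b). This proves the claim.

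For $\g=wg$ with $w\in W$ and $g\in G'$, put
\[
s(\g):=\sigma(w)\,\hat g .
\]
Then $s(\g)_*=\g$ by (a), since $r_E^{-1}=r_E$.

It remains to show that $s$ is multiplicative on $\Lambda(G')$. Let $\g=wg$ and $\g'=w'g'$ belong to that group, and write $w'=r_{E'_1}\cdots r_{E'_l}$. Then
\[
\g\g'=(w\cdot gw'g^{-1})\,gg',\qquad gw'g^{-1}=r_{gE'_1}\cdots r_{gE'_l}.
\]
Compute $\sigma(w\cdot gw'g^{-1})$ by appending this word to a word for $w$. The letters of $w$ contribute $\sigma(w)$. By \eqref{eq:eps}, the letter $r_{gE'_j}$ receives the exponent
\[
\eps(w\cdot gw'_{j-1}g^{-1}\cdot gE'_j)=\eps(\g\, w'_{j-1}E'_j)=\eps(w'_{j-1}E'_j),
\]
which is the exponent of the $j$th factor of $\sigma(w')$. So (c) gives
\[
\sigma(w\cdot gw'g^{-1})=\sigma(w)\,\hat g\,\sigma(w')\,\hat g^{-1}.
\]
Therefore $s(\g\g')=\sigma(w)\,\hat g\,\sigma(w')\,\hat g'=s(\g)s(\g')$.
\end{proof}

\begin{remark}
For example, if $E\cdot E'=1$ then the parabolic element $(r_Er_{E'})^2$ lies in $\Lambda_n$, and \eqref{eq:sigma} lifts it to $(\tau_E\tau_{E'}^{-1})^2$.
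\end{remark}

\subsection{The twists}

\begin{lemma}[{\bf Twisting along an exceptional curve}]\label{lemma:twist}
Every neighborhood of $E\in\Ecal$ contains a compact, $G_E$-invariant neighborhood $N_E$ with the following property. There is a diffeomorphism $\tau_E$ of $X$, supported in the interior of $N_E$, that commutes with $G_E$, preserves $\mu$ and acts on $H$ as $r_E$.
\end{lemma}
\begin{proof}
Blow down $E$ to a point $p$. The group $G_E$ acts on the resulting surface and fixes $p$. Being finite, it acts linearly in suitable holomorphic coordinates centered at $p$. By Lemma \ref{lemma:G}(2) it acts there by the scalars $\pm1$. Rescale the coordinates so that their closed unit ball is as small a neighborhood of $p$ as we wish, and let $N_E$ be its preimage in $X$.

Complex conjugation $z\mapsto\bar z$ of $\CC^2=\RR^4$ lies in the connected group $\SO(4)$. Choose a smooth path $A:[0,1]\to\SO(4)$ that equals complex conjugation on $[0,\frac13]$ and the identity on $[\frac23,1]$. The map
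\[
z\mapsto A(|z|)z
\]
is a diffeomorphism of the ball that commutes with $-1$. Near the origin it is complex conjugation, so it lifts to the blow-up, where it is given near $E$ by $(z,\ell)\mapsto(\bar z,\bar\ell)$. Extend it by the identity to a diffeomorphism $\tau$ of $X$.

This diffeomorphism commutes with $G_E$ and reverses the orientation of $E$. Since $\partial N_E$ is a $3$-sphere, every class in $E^\perp$ is represented by a cycle outside $N_E$, and is therefore fixed. So $\tau_*=r_E$.

We correct the volume by Moser's argument \cite{Ms}. The form $\tau^*\mu-\mu$ is $G_E$-invariant, has compact support in the interior of $N_E$, and has integral zero. So it equals $d\eta$ for a $3$-form $\eta$ with compact support in that interior. By averaging we may take $\eta$ to be $G_E$-invariant. The forms $\mu_t:=\mu+t\,d\eta$ with $0\le t\le 1$ are volume forms. Define vector fields $\xi_t$ by $i_{\xi_t}\mu_t=-\eta$, and let $\psi$ be the time one map of their flow. Then $\psi$ is isotopic to the identity, commutes with $G_E$, is supported in the interior of $N_E$, and satisfies $\psi^*\tau^*\mu=\mu$. We take $\tau_E:=\tau\psi$.
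\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $E_1,\dots,E_m$ represent the $G$-orbits in $\Ecal$. By Lemma \ref{lemma:G}(3) there is a finite list of pairs $(E_i,gE_j)$ of disjoint curves, with $g\in G$, such that every pair of disjoint members of $\Ecal$ is $G$-equivalent to one on the list. Apply Lemma \ref{lemma:twist} to each $E_i$, with neighborhoods so small that
\[
N_{E_i}\cap gN_{E_j}=\emptyset
\]
for every pair on the list.

For $g\in G$ define $N_{gE_i}:=gN_{E_i}$ and $\tau_{gE_i}:=g\,\tau_{E_i}\,g^{-1}$. These are well defined, because $G_{E_i}$ preserves $N_{E_i}$ and commutes with $\tau_{E_i}$. Conditions (a) and (c) of Proposition \ref{prop:lift} now hold for $G'=G$, acting by automorphisms of $X$. If $E\cdot E'=0$ then $N_E$ and $N_{E'}$ are disjoint, and so (b) holds as well.

Proposition \ref{prop:lift} gives a lift of $\Lambda(G)$, and this group contains $\Lambda_n$ by Proposition \ref{prop:gamma2}. The lift preserves $\mu$ because $G$ and all the $\tau_E$ do.\qed

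\section{Fixing a ball: proof of Theorem \ref{thm:ball}}\label{sect:ball}
By Proposition \ref{prop:gamma2}, the group $\Lambda(G')$ has finite index in $\Orth(H)$ whenever $G'$ has finite index in $G$. So it suffices to find data as in Proposition \ref{prop:lift}, with $G'$ of finite index, for which all the $\hat g$ and all the $\tau_E$ fix one ball pointwise.

For $n\le 8$ we take $G'$ trivial. Choose a closed ball that misses the finitely many exceptional curves. Then repeat the construction of Section \ref{sect:main} with neighborhoods $N_E$ that miss this ball.

For $n=9$ no holomorphic translation other than the identity fixes a ball. We therefore deform the translations to smooth ones that have finite order over a small disk in the base.

\subsection{Deforming the translations}
Let $t_1,\dots,t_8$ be a basis of $\MW$. Let $S\subset\MW$ be the set of $t$ for which $tO$ is disjoint from $O$. We saw in the proof of Lemma \ref{lemma:G} that $S$ is finite.

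Choose a disk $U\subset\PP^1$ over which $\pi$ is smooth, and a point $u_0\in U$. Identify $\pi^{-1}(U)$, as a smooth bundle of groups, with $U\times T$, where $T:=\RR^2/\ZZ^2$. Over $U$, the automorphism $t_i$ is translation by a smooth function $a_i:U\to\RR^2$. For $t=t_1^{m_1}\cdots t_8^{m_8}$ put $a_t:=\sum m_ia_i$. Note that $a_t(u_0)\notin\ZZ^2$ for $t\in S$.

Choose $q_i\in\QQ^2$ close to $a_i(u_0)$, and put $q_t:=\sum m_iq_i$. Let $\rho:U\to[0,1]$ be a smooth function, supported in a small neighborhood of $u_0$, that equals $1$ on a disk $V$ around $u_0$. Define $\hat t$ to be $t$ outside $\pi^{-1}(U)$, and to be translation by
\[
(1-\rho)\,a_t+\rho\, q_t
\]
over $U$. This expression is additive in $t$, so $t\mapsto\hat t$ is a homomorphism $\MW\to\Diff^+(M_9)$. Each $\hat t$ is isotopic to $t$, and hence $\hat t_*=t$.

We take the $q_i$ so close to the $a_i(u_0)$, and the support of $\rho$ so small, that for each $t$ in the finite set $S$ the function above avoids $\ZZ^2$ on the support of $\rho$. Then
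\begin{equation}\label{eq:disjoint}
\hat t(O)\cap O=\emptyset\qquad\text{for all }t\in S .
\end{equation}
Over $V$ the new action is through the homomorphism $\MW\to T$, $t\mapsto q_t$, whose image $Q$ is finite. Let $G'$ be its kernel. This is a finite index subgroup of $G$ whose new action is trivial on $\pi^{-1}(V)$.

\subsection{Conclusion of the proof}
Choose a closed ball $B\subset V\times(T\smallsetminus Q)$. Its translates $\hat t(B)$ are finite in number, and they all miss $O$. By this and \eqref{eq:disjoint}, we can apply Lemma \ref{lemma:twist} with a neighborhood $N_O$ that misses all these translates, and for which $N_O\cap\hat t(N_O)=\emptyset$ when $t\in S$. As $\MW$ acts simply transitively on $\Ecal$, we may define
\[
\tau_{tO}:=\hat t\,\tau_O\,\hat t^{-1}\qquad (t\in\MW).
\]

Conditions (a) and (c) of Proposition \ref{prop:lift} are clear. If $tO\cdot t'O=0$ then $t^{-1}t'\in S$, so $\hat t(N_O)$ and $\hat t'(N_O)$ are disjoint. This gives (b). Finally, $B$ misses every $\hat t(N_O)$ and lies over $V$. So it is fixed pointwise by all the twists and by $\hat g$ for all $g\in G'$.\qed

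\section{The obstruction at level two, and the applications}

\begin{proof}[Proof of Proposition \ref{prop:level2}]
The reflections $r_{e_1},\dots,r_{e_n}$ generate a subgroup $A\cong(\ZZ/2)^n$ of $\G(2)$. Suppose that $A$ lifts to $\Diff^+(M_n)$.

If a finite group acts smoothly on a closed manifold $Y$ and the size of every orbit is divisible by $d$, then an equivariant triangulation shows that $d$ divides $\chi(Y)$. We apply this to $M_n$, whose Euler characteristic is $n+3$, and to the fixed set of $r_{e_1}$. The latter is $A$-invariant, and its Euler characteristic is the Lefschetz number of $r_{e_1}$, which is $n+1$.

If $n$ is even, it follows that $A$ has a fixed point. If $n$ is odd, one of these two numbers is not divisible by $4$, and so $A$ has an orbit with at most two points. Since $n\ge 4$, in both cases a subgroup $(\ZZ/2)^4$ of $A$ fixes a point. It acts faithfully on the tangent space at that point, and so embeds in $\SO(4)$. But commuting involutions can be diagonalized simultaneously, and the diagonal subgroup of $\SO(4)$ has order $8$. This is a contradiction.
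\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flat}]
For (1), let $\G(4)$ act on $M_n$ through the homomorphism $s$ of Theorem \ref{thm:main}, and take the bundle
\[
\G(4)\bs(\HH^n\times M_n)\to\G(4)\bs\HH^n .
\]
For (2), with either topology on $\Diff^+(M_n)$, the composite of the given map with $s^*$ is the restriction map $H^*(\Mod(M_n);V)\to H^*(\Lambda_n;V)$. This is injective by transfer, since $\Lambda_n$ has finite index.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sum}]
Form the connected sum inside the ball of Theorem \ref{thm:ball}, and extend the action by the identity over $N$.
\end{proof}

\end{document}
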